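\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ed}{\operatorname{ed}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Essential $p$-dimension of isogenies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14K02, 14L30, 14F20}
\keywords{Essential dimension, abelian variety, isogeny, equivariant cohomology}

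\begin{abstract}
The essential $p$-dimension of a finite cover counts the parameters needed to define it when auxiliary covers of degree prime to $p$ are allowed. B.~Farb, M.~Kisin and J.~Wolfson showed that multiplication by $p$ on a complex abelian variety $A$ has essential $p$-dimension $\dim A$ if $p$ is large enough in terms of $A$. We prove this for every prime $p$, which settles the $p$-local form of a conjecture of P.~Brosnan. The result extends to semiabelian varieties and, for odd $p$, to all fields of characteristic different from $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a ground field $k$ in which $p$ is invertible. Varieties are quasi-projective. Outside Section~\ref{s.derivations}, all fields contain $k$.

Let $G$ be an algebraic group over $k$ and let $\alpha$ be a $G$-torsor over a field $K$. The \emph{essential dimension} $\ed(\alpha)$ is the least transcendence degree over $k$ of a subfield of $K$ over which $\alpha$ can be defined. The \emph{essential $p$-dimension} $\ed(\alpha;p)$ is the least value of $\ed(\alpha_{K'})$ for finite extensions $K'/K$ of degree prime to $p$. These notions originate in \cite{BR} and \cite{RY}.

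An isogeny $\varphi\colon A\to B$ of semiabelian varieties is a torsor under its kernel. We write $\ed(\varphi)$ and $\ed(\varphi;p)$ for the invariants of its generic fibre, so that
\begin{equation}\label{e.trivial}
\ed(\varphi;p)\le \ed(\varphi)\le \dim A .
\end{equation}
(For a Galois field extension it does not matter whether one descends the torsor or only the extension; see \cite[Lemma 2.2]{BR}.) The isogeny is called \emph{incompressible} if $\ed(\varphi)=\dim A$, and \emph{$p$-incompressible} if $\ed(\varphi;p)=\dim A$.

Let $[m]_A$ denote multiplication by $m$. If $A$ is a split torus, then $[p]_A$ extracts $p$th roots of independent variables, and it is $p$-incompressible by the fixed point method of \cite{RY}. On an abelian variety there are no fixed points to use. P.~Brosnan conjectured that the multiplication maps of complex abelian varieties are nevertheless incompressible; see \cite[Section 6]{FS}. We are concerned with the stronger, $p$-local form of his conjecture, which is the one studied in \cite{FKW2}.

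\begin{conj}\label{conj}
If $A$ is a complex abelian variety, then $[p]_A$ is $p$-incompressible for every prime $p$.
\end{conj}

For very general $A$ this follows from O.~Gabber's appendix to \cite{CT}. N.~Fakhruddin and R.~Saini \cite{FS} treated abelian varieties of dimension at most $3$, for a set of primes of positive density. B.~Farb, M.~Kisin and J.~Wolfson \cite{FKW2} used prismatic cohomology to prove it for all $p$ beyond a bound that depends on $A$. J.~Koll\'ar and Z.~Zhuang \cite{KZ} then proved the absolute form of the conjecture: $\ed([m]_A)=\dim A$ for all $m\ge2$. Their argument uses the fact that the target of a compression is dominated by an abelian variety. This property is lost once auxiliary covers are allowed. To our knowledge Conjecture~\ref{conj} has remained open.

Our main result is the following.

\begin{thm}\label{t.main}
Let $A$ be a semiabelian variety over $k$ and let $m$ be a positive multiple of $p$. Assume that $p$ is odd or that $\Char k=0$. Then
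\[ \ed([m]_A;p)=\dim A . \]
In particular, Conjecture~\ref{conj} is true.
\end{thm}

Our argument has some features in common with the work of R.~L\"otscher, M.~MacDonald, A.~Meyer and Z.~Reichstein \cite{LMMR} on tori and finite $p$-groups, which builds on that of N.~Karpenko and A.~Merkurjev \cite{KM}. They work up to field extensions and isogenies of degree prime to $p$, and single out a central subgroup $C(G)$ killed by $p$. The essential $p$-dimension of a versal $G$-torsor is then read off from the smallest representation that is faithful on $C(G)$.

An isogeny of abelian varieties is in general far from versal, so their formula does not apply to it. We work on the target $Y$ of a compression instead, one stratum at a time. Extensions of degree prime to $p$ allow us to make $Y$ smooth and projective in any characteristic. We stratify $Y$ by the stabilizers in $C(G)$. The normal space to a stratum is a faithful representation of that stabilizer. Its dimension bounds the size of the stratum, and its top Chern class allows cohomology classes to be tested on the strata. To state the resulting lower bound, put
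\[ q=p \ \text{ if $p$ is odd}, \qquad q=4 \ \text{ if $p=2$}. \]
Cohomology of varieties is \'etale cohomology.

\begin{thm}\label{t.lower}
Let $X$ be a smooth irreducible projective variety over an algebraically closed field $k$. Let $x_1,\dots,x_r\in H^1(X,\FF_p)$ be classes with $x_1\cdots x_r\neq0$ in $H^r(X,\FF_p)$.

\smallskip
(a) If $\alpha\in H^1(X,(\ZZ/q)^r)$ reduces to $(x_1,\dots,x_r)$ modulo $p$, then
\[ \ed(\alpha_{k(X)};p)\ge r/2 . \]

(b) If $p=2$ and $x_i^2=0$ for all $i$, then the $(\ZZ/2)^r$-torsor $\alpha=(x_1,\dots,x_r)$ satisfies $\ed(\alpha_{k(X)};2)\ge r/3$.
\end{thm}

The usual cohomological lower bound, used in \cite{FKW2}, needs a product that is non-zero at the generic point of $X$. Theorem~\ref{t.lower} only needs a product that is non-zero on $X$ itself. For abelian varieties this condition is automatic.

\begin{thm}\label{t.isogeny}
Let $\varphi$ be an isogeny of abelian varieties over $k$, with kernel $N$.

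\smallskip
(a) If $N(\bar k)$ contains $(\ZZ/q)^r$, then $\ed(\varphi;p)\ge r/2$.

\smallskip
(b) If $p=2$ and $N(\bar k)$ contains $(\ZZ/2)^r$, then $\ed(\varphi;2)\ge r/3$.
\end{thm}

Part (a) is sharp; see Remark~\ref{r.sharp}. For $\ed(\varphi)$ in characteristic zero, the bound of \cite{KZ} is at least as strong. Theorem~\ref{t.isogeny} goes further in that it bounds $\ed(\varphi;p)$ and holds in positive characteristic. There even the following consequence seems to be new. It applies, for instance, to supersingular abelian varieties.

\begin{cor}\label{c.absolute}
Let $A$ be an abelian variety over any field, and let $m\ge3$ be invertible in that field. Then $[m]_A$ is incompressible.
\end{cor}

Theorem~\ref{t.isogeny} does not give the $2$-incompressibility of $[2]_A$. In characteristic zero we obtain it by a separate argument, based on $p$-adic Taylor series, which works for every $p$. We do not know whether $[2]_A$ is always $2$-incompressible in odd characteristic. In that case we prove only that $\ed([2]_A;2)\ge\frac23\dim A$ and $\ed([4]_A;2)=\dim A$ for an abelian variety $A$.

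Section~\ref{s.primetop} contains the reductions that use extensions of degree prime to $p$. The stratification by $C(G)$ is studied in Section~\ref{s.strata} and leads to Theorem~\ref{t.lower} in Section~\ref{s.lower}. Theorem~\ref{t.isogeny} and its consequences are derived in Section~\ref{s.isogenies}. Section~\ref{s.derivations} gives the argument in characteristic zero. In Section~\ref{s.main} we add the toric part and complete the proof of Theorem~\ref{t.main}.

\section{Extensions of degree prime to $p$}\label{s.primetop}

The first two lemmas are standard; compare \cite[Section 3]{LMMR}.

\begin{lem}\label{l.compositum}
Let $E/F$ be a finite field extension of degree prime to $p$, and let $F'/F$ be any field extension. Then $E$ embeds over $F$ into a finite extension of $F'$ of degree prime to $p$.
\end{lem}

\begin{proof}
The dimension of the $F'$-algebra $E\otimes_FF'$ is an integer combination of the degrees of its residue fields. So one of these degrees is prime to $p$.
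\end{proof}

\begin{lem}\label{l.monotone}
(a) If a torsor $\beta$ is induced from $\alpha$ by a homomorphism of algebraic groups, then $\ed(\alpha;p)\ge\ed(\beta;p)$.

(b) The essential $p$-dimension of an isogeny $\varphi\colon A\to B$ does not increase when $k$ is replaced by its algebraic closure $\bar k$.
\end{lem}

\begin{proof}
(a) A field of definition of $\alpha_{K'}$ is also one of $\beta_{K'}$.

(b) Suppose that $K'/k(B)$ has degree prime to $p$, and that over $K'$ the generic fibre of $\varphi$ descends to $K_0$. By Lemma~\ref{l.compositum}, $K'$ embeds into an extension of $\bar k(B)$ of degree prime to $p$. Over this extension the generic fibre descends to $K_0\bar k$.
\end{proof}

From now on we assume that $k$ is algebraically closed.

Let $G$ be a finite $p$-group and let $L/K$ be a $G$-Galois extension of finitely generated fields over $k$. If $K'/K$ has degree prime to $p$, then $L'=L\otimes_KK'$ is a field. By Galois theory,
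\begin{equation}\label{e.subfield}
\ed(L/K;p)=\min\trdeg_kL_0 .
\end{equation}
Here the minimum is over all such $K'$ and all $G$-stable subfields $L_0\subset L'$ on which $G$ acts faithfully. For such a subfield we put $K_0=L_0^G$. Then $L'=L_0\otimes_{K_0}K'$.

\begin{lem}\label{l.model}
Let $G$ be a finite abelian $p$-group and let $L_0/K_0$ be a $G$-Galois extension of finitely generated fields over $k$. There is a finite extension $K_1/K_0$ of degree prime to $p$ such that $L_1=L_0\otimes_{K_0}K_1$ is the function field of a smooth projective $G$-variety.
\end{lem}

In characteristic zero one may take $K_1=K_0$, by equivariant resolution of singularities.

\begin{proof}
Choose a projective model $B_0$ of $K_0$ and a dense open subset $U\subset B_0$ over which $L_0/K_0$ extends to a $G$-torsor. We apply Gabber's theorem on alterations \cite[Expos\'e X, Theorem 2.1]{ILO}. It gives a smooth irreducible projective variety $B$ and a generically finite morphism $B\to B_0$ of degree prime to $p$, such that the preimage of $B_0\setminus U$ is the support of a strict normal crossing divisor $D_1+\dots+D_n$. Put $K_1=k(B)$.

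The extension $L_1/K_1$ is tamely ramified. Fix a compatible system of roots of unity, and let $g_j\in G$ be the monodromy around $D_j$. Let $\Lambda$ be the kernel of the map $\ZZ^n\to G$, $e_j\mapsto g_j$. Let $\Sigma$ be the fan formed by the cones $\sigma_I=\sum_{j\in I}\mathbb{R}_{\ge0}e_j$, where $I\subset\{1,\dots,n\}$.

Consider a point of $B$ that lies on $D_j$ exactly for $j\in I$. Local equations of these divisors define a smooth morphism from a neighbourhood of the point to $\mathbb{A}^I$, the toric variety of $(\sigma_I,\ZZ^I)$. By Abhyankar's lemma \cite[Expos\'e XIII, Section 5]{SGA1}, the normalization of $B$ in $L_1$ is, \'etale locally at this point, a disjoint union of copies of the pullback of the toric variety of $(\sigma_I,\Lambda\cap\ZZ^I)$.

Choose a projective subdivision of $\Sigma$ that is regular with respect to the lattice $\Lambda$. It defines a projective toroidal modification $B'\to B$; see \cite[Chapter I, \S2 and Chapter II, \S2]{KKMS}. Let $Y$ be the normalization of $B'$ in $L_1$. This is a projective $G$-variety. \'Etale locally it is smooth over the toric variety of the subdivided cone $\sigma_I$ with lattice $\Lambda\cap\ZZ^I$. That toric variety is smooth, and hence so is $Y$.
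\end{proof}

\begin{prop}\label{p.compression}
Let $G$ be a finite abelian $p$-group and let $\widetilde X\to X$ be a connected $G$-torsor over a smooth irreducible projective variety. Let $d$ be the essential $p$-dimension of its generic fibre. Then there exist

\smallskip
(i) a smooth irreducible $d$-dimensional variety $Y$ with a faithful $G$-action,

\smallskip
(ii) an irreducible projective variety $X'$ with a generically finite surjective morphism $h\colon X'\to X$ of degree prime to $p$, and

\smallskip
(iii) a $G$-equivariant morphism $\widetilde X\times_XX'\to Y$.
\end{prop}

\begin{proof}
Put $L=k(\widetilde X)$ and $K=k(X)$. Choose $K'$ and $L_0$ attaining the minimum in \eqref{e.subfield}. Lemma~\ref{l.model} provides $K_1$ and a smooth projective model $Y$ of $L_1$. By Lemma~\ref{l.compositum} we may enlarge $K'$ so that it contains $K_1$. Then $L_1\subset L'$.

Let $\Gamma$ be the closure of the image of $\Spec L'\to\widetilde X\times Y$. It is projective and $G$-stable, and $G$ acts freely on it. Its function field lies between $L$ and $L'$, so $\Gamma\to\widetilde X$ has degree prime to $p$. Put $X'=\Gamma/G$. The map $\Gamma\to\widetilde X\times_XX'$ is a morphism of $G$-torsors over $X'$, hence an isomorphism. The projection $\Gamma\to Y$ gives (iii).
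\end{proof}

\section{The group $C(G)$ and its strata}\label{s.strata}

In this section $G$ is a finite abelian $p$-group acting faithfully on a smooth irreducible variety $Y$. For such a group, the subgroup introduced in \cite[Section 4]{LMMR} is
\[ C(G)=\{g\in G\mid pg=0\} . \]

We write $H^*_G(Y)$ for the cohomology of the quotient stack $[Y/G]$ with coefficients in $\FF_p$, and we identify $\mu_p$ with $\FF_p$. In any bounded range of degrees this is the cohomology of the smooth variety $(Y\times U)/G$, where $U$ is the free locus in a suitable representation of $G$. So the K\"unneth formula, the Gysin sequence and the self-intersection formula are available.

For a subgroup $E\subset C(G)$, let $Y_E$ be the set of points whose stabilizer in $C(G)$ is exactly $E$. It is open in the fixed locus $Y^E$, which is smooth because $|E|$ is invertible in $k$. A \emph{stratum} with group $E$ is the union of the $G$-translates of one connected component of $Y_E$.

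The two results below adapt the argument of M.~Atiyah and R.~Bott \cite[Section 13]{AB} and J.~Duflot \cite{Du}. The use of the addition map $E\times G\to G$ goes back to C.~Broto and H.-W.~Henn \cite{BH}.

\begin{lem}\label{l.normal}
Let $Z$ be a stratum of codimension $c$ with group $E$.

\smallskip
(a) $c\ge\rank E$.

\smallskip
(b) The top Chern class $e\in H^{2c}_G(Z)$ of the normal bundle of $Z$ is not a zero divisor in $H^*_G(Z)$.
\end{lem}

\begin{proof}
(a) Let $z\in Z(k)$. Since $Y$ is irreducible and $|E|$ is invertible in $k$, the group $E$ acts faithfully on $T_zY$, and $(T_zY)^E=T_zZ$. So the normal space at $z$ is a faithful representation $\chi_1\oplus\dots\oplus\chi_c$ of $E$ in which no character $\chi_i$ is trivial. Faithfulness means that the $\chi_i$ generate the character group of $E$. Hence $c\ge\rank E$.

(b) As $E$ acts trivially on $Z$, the addition map $E\times G\to G$ induces a ring homomorphism
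\[ \mu\colon H^*_G(Z)\to H^*_{E\times G}(Z)=H^*(E)\otimes H^*_G(Z) . \]
It is injective, because restriction to $0\times G$ is a left inverse. Grade the target by the degree in the second factor. We have $H^0_G(Z)=\FF_p$. Restricting to $E\times0$ and to the point $z$, we see that the component of $\mu(e)$ of degree $0$ is $e_0\otimes1$, where
\[ e_0=c_1(\chi_1)\cdots c_1(\chi_c)\in H^*(E) . \]

The first Chern classes of a basis of characters of $E$ generate a polynomial subring of $H^*(E)$, over which $H^*(E)$ is free. The class $e_0$ is a product of non-zero linear forms in this subring, so multiplication by $e_0$ is injective on $H^*(E)$. If $a\ne0$, the lowest non-zero component of $\mu(a)$ therefore remains non-zero after multiplication by $e_0\otimes1$. Thus $\mu(ea)\ne0$.
\end{proof}

Number the strata $Z_1,\dots,Z_n$ so that the orders of their groups are non-decreasing. Let $c_i$ be the codimension of $Z_i$, and put $U_i=Z_1\cup\dots\cup Z_i$. For each $s$, the points whose stabilizer in $C(G)$ has order at most $p^s$ form an open set, in which the strata with group of order $p^s$ are closed. Hence $U_i$ is open in $Y$, and $Z_i$ is closed in $U_i$.

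\begin{prop}\label{p.strata}
(a) For each $i$ there is an exact sequence of $H^*(G)$-modules
\[ 0\to H^{*-2c_i}_G(Z_i)\to H^*_G(U_i)\to H^*_G(U_{i-1})\to0 . \]

(b) A class in $H^*_G(Y)$ that vanishes on every stratum is zero.
\end{prop}

\begin{proof}
Let $j\colon Z_i\to U_i$ be the inclusion. By the self-intersection formula and Lemma~\ref{l.normal}(b), the map $j^*j_*$ is injective. Hence $j_*$ is injective, and the Gysin sequence gives (a).

Let $a$ vanish on every stratum, and suppose by induction that $a$ vanishes on $U_{i-1}$. Then $a|_{U_i}=j_*b$ for some $b$, and $j^*j_*b=a|_{Z_i}=0$. So $b=0$ and $a$ vanishes on $U_i$. This proves (b).
\end{proof}

\section{Proof of Theorem~\ref{t.lower}}\label{s.lower}

Let $G$ be $(\ZZ/q)^r$ in case (a) of the theorem and $(\ZZ/2)^r$ in case (b). Let $\xi_1,\dots,\xi_r$ be the standard basis of $H^1(G)=\Hom(G,\FF_p)$. The theorem rests on the following vanishing statement.

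\begin{prop}\label{p.vanishing}
Let $G$ act faithfully on a smooth irreducible variety $Y$ of dimension $d$.

\smallskip
(a) If $G=(\ZZ/q)^r$ and $r>2d$, then $\xi_1\cdots\xi_r=0$ in $H^r_G(Y)$.

\smallskip
(b) If $G=(\ZZ/2)^r$ and $r>3d$, then $H^r_G(Y)=\sum_i\xi_i^2\,H^{r-2}_G(Y)$.
\end{prop}

We first deduce Theorem~\ref{t.lower}. In both cases the $x_i$ have square zero; in case (a) this is checked at the start of the proof below. Since their product is non-zero, they are linearly independent. So the monodromy group of $\alpha$ surjects onto $G/pG$ and is therefore all of $G$. Thus the torsor $\widetilde X\to X$ defined by $\alpha$ is connected.

Let $d=\ed(\alpha_{k(X)};p)$, and take $Y$ and $h\colon X'\to X$ from Proposition~\ref{p.compression}. The composite
\[ H^*(G)\to H^*_G(Y)\to H^*_G(\widetilde X\times_XX')=H^*(X',\FF_p) \]
sends $\xi_i$ to $h^*x_i$. Suppose that the asserted bound on $d$ fails. Then Proposition~\ref{p.vanishing} gives $h^*x=0$, where $x=x_1\cdots x_r$.

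By Poincar\'e duality on $X$ there is a class $y$ such that $xy$ has top degree and trace $1$. The trace of $h^*(xy)$ on $X'$ is then $\deg h$; see \cite[Expos\'e XVIII, 2.9]{SGA4}. This is non-zero in $\FF_p$, which contradicts $h^*x=0$. \qed

\begin{proof}[Proof of Proposition~\ref{p.vanishing}]
(a) Every $\xi\in H^1(G)$ has square zero. For odd $p$ this follows from graded commutativity. For $p=2$, the class $\xi^2$ is the Bockstein of $\xi$, which vanishes because $\xi$ lifts to $\ZZ/4$. So, up to a non-zero scalar, the product $\xi_1\cdots\xi_r$ does not depend on the basis of $H^1(G)$.

By Proposition~\ref{p.strata}(b) it is enough to show that this product vanishes on each stratum $Z$. Let $E$ be the group of $Z$ and $s$ its rank. Put
\[ G_E=\{g\in G\mid (q/p)g\in E\} . \]
Multiplication by $q/p$ maps $G$ onto $C(G)$, so $G/G_E\simeq C(G)/E\simeq(\ZZ/p)^{r-s}$. After a change of basis we may assume that $\xi_1,\dots,\xi_{r-s}$ are trivial on $G_E$.

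If $g\in G$ fixes a point of $Z$, then so does $(q/p)g\in C(G)$, and hence $g\in G_E$. It follows that $G/G_E$ acts freely on the variety $Z/G_E$. So $Z/G_E\to Z/G$ is a $G/G_E$-torsor. Therefore the images of $\xi_1,\dots,\xi_{r-s}$ in $H^1_G(Z)$ are pulled back from the variety $Z/G$.

By Lemma~\ref{l.normal}(a) this variety has dimension at most $d-s$. Its cohomology thus vanishes in degrees above $2(d-s)$; see \cite[Expos\'e X, 4.3]{SGA4}. Since $r-s>2(d-s)$, the product $\xi_1\cdots\xi_{r-s}$ already vanishes in $H^*_G(Z)$.

\smallskip
(b) Let $P=\FF_2[\xi_1^2,\dots,\xi_r^2]$. This ring contains the square of every element of $H^1(G)$. Let $Z$ be a stratum of codimension $c$ whose group $E$ has rank $s$. Write $G=E\times G'$. Then $G'$ acts freely on $Z$, so
\[ H^*_G(Z)=\FF_2[u_1,\dots,u_s]\otimes H^*(Z/G,\FF_2), \]
where $u_1,\dots,u_s$ is a basis of the characters of $G$ that are trivial on $G'$.

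As a $P$-module, $H^*_G(Z)$ is generated by the products of square-free monomials in the $u_i$ with classes on $Z/G$. These have degree at most $s+2(d-c)$. After the shift by $2c$ in Proposition~\ref{p.strata}(a), the bound becomes $s+2d$. By Lemma~\ref{l.normal}(a) we have $s\le c\le d$. Hence $H^*_G(Y)$ is generated as a $P$-module in degrees at most $3d$, which proves (b).
\end{proof}

\begin{rem}
Part (a) fails for $G=(\ZZ/2)^r$. The class $\xi_1\cdots\xi_r$ is non-zero on the subgroup generated by $(1,\dots,1)$. So it is non-zero in $H^r_G(Y)$ whenever this element has a fixed point, and that can happen on a curve.
\end{rem}

\section{Isogenies of abelian varieties}\label{s.isogenies}

Recall that for an abelian variety $B$, the ring $H^*(B,\FF_p)$ is the exterior algebra on $H^1(B,\FF_p)$. This includes the case $p=2$; see \cite[Section 15]{Mi}.

\begin{proof}[Proof of Theorem~\ref{t.isogeny}]
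Let $\varphi\colon A\to B$ be the isogeny. By Lemma~\ref{l.monotone}(b) we may keep the assumption $k=\bar k$. Let $G$ be $(\ZZ/q)^r$ in case (a) and $(\ZZ/2)^r$ in case (b). A finite abelian group that contains $G$ also surjects onto $G$. So there is a surjection $N\to N/N^0=N(k)\to G$. Let $N'$ be its kernel.

The $G$-torsor induced by $\varphi$ is $A/N'\to B$. It is connected, so the corresponding classes $x_1,\dots,x_r\in H^1(B,\FF_p)$ are linearly independent. Their product is therefore non-zero, and their squares are zero. Now apply Theorem~\ref{t.lower} and Lemma~\ref{l.monotone}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.absolute}]
An integer $m\ge3$ is divisible by an odd prime or by $4$. So for a suitable $p$ the kernel of $[m]_A$ contains $(\ZZ/q)^{2\dim A}$ over the algebraic closure. Apply Theorem~\ref{t.isogeny}(a) and \eqref{e.trivial}.
\end{proof}

\begin{rem}\label{r.sharp}
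The isogeny $[q]\times\mathrm{id}$ of $A_1\times A_2$ has kernel $(\ZZ/q)^r$ with $r=2\dim A_1$. It is pulled back from $A_1$, so its essential dimension is at most $r/2$. Thus Theorem~\ref{t.isogeny}(a) is sharp.
\end{rem}

The same argument applies to varieties that map to an abelian variety. Results of this kind for large $p$ are in \cite{FKW2}. The condition on $p$ below is purely numerical.

\begin{cor}
Let $X$ be a smooth irreducible projective variety of dimension $n$ and let $f\colon X\to A$ be a morphism to an abelian variety. Suppose that there are line bundles $M_1,\dots,M_n$ on $A$ such that the intersection number $(f^*M_1\cdots f^*M_n)$ is prime to $p$. Then the pullback of $[q]_A$ to $k(X)$ has essential $p$-dimension $n$.
\end{cor}

\begin{proof}
Choose an isomorphism $A[q]\simeq(\ZZ/q)^{2\dim A}$. The coordinates of the torsor $[q]_A$ reduce to a basis of $H^1(A,\FF_p)$. By assumption $f^*$ is non-zero on $H^{2n}(A,\FF_p)$, so some product of $2n$ of these basis elements is non-zero on $X$. Apply Theorem~\ref{t.lower}(a) to these $2n$ coordinates, and use Lemma~\ref{l.monotone}(a).
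\end{proof}

\section{Derivations in mixed characteristic}\label{s.derivations}

This section is independent of Sections~\ref{s.strata}--\ref{s.isogenies}. Its result is needed only for $p=2$, but the proof is the same for all $p$.

\begin{prop}\label{p.charzero}
If $\Char k=0$ and $A$ is an abelian variety over $k$, then $\ed([p]_A;p)=\dim A$.
\end{prop}

Reduction to residue characteristic $p$ was used to prove incompressibility in \cite{FKW1} and \cite{FS}. We apply it to a vector field tangent to the fibres of a compression. The Taylor expansion at a generic point in the next lemma is a standard device in the theory of $p$-adic differential equations; see \cite{DR}.

\begin{lem}\label{l.taylor}
Let $R\subset S$ be discrete valuation rings of characteristic $0$ and residue characteristic $p$, whose fraction fields form a finite extension $K\subset L$. Let $\partial$ be a derivation of $L$ with $\partial(R)\subset R$. Suppose that $L$ is spanned over $K$ by elements killed by $\partial$. Then $p\,\partial(S)$ is contained in the maximal ideal $\mm_S$ of $S$.
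\end{lem}

\begin{proof}
By the Leibniz rule,
\[ \Psi\colon L\to L[[t]],\qquad \Psi(f)=\sum_{n\ge0}\frac{p^n}{n!}\,\partial^n(f)\,t^n \]
is a ring homomorphism. For $n\ge1$ the $p$-adic valuation of $n!$ is at most $n-1$. Hence
\begin{equation}\label{e.congruence}
\Psi(f)\in f+pR[[t]]\qquad\text{for all } f\in R .
\end{equation}
We have $K=R[1/p]$ and $L=S[1/p]$, and $\Psi(b)=b$ whenever $\partial b=0$. The spanning hypothesis therefore gives $\Psi(L)\subset S[[t]][1/p]$.

Let $S_0$ be the integral closure of $R$ in $L$, and let $f\in S_0$. By \eqref{e.congruence}, $\Psi(f)$ is integral over $S[[t]]$. It also lies in the fraction field of $S[[t]]$. This ring is regular, hence integrally closed, so $\Psi(f)\in S[[t]]$. If moreover $f\notin\mm_S$, then $\Psi(f)$ is a unit of $S[[t]]$, since its constant term is $f$. As $S$ is the localization of $S_0$ at $\mm_S\cap S_0$, we conclude that
\[ \Psi(S)\subset S[[t]] . \]

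Let $\kappa_R\subset\kappa_S$ be the residue fields. The kernel of the composite $S\to S[[t]]\to\kappa_S[[t]]$ is a prime ideal containing $p$, so it is $\mm_S$. We obtain a homomorphism $\psi\colon\kappa_S\to\kappa_S[[t]]$, which is the identity on $\kappa_R$ by \eqref{e.congruence}. Since $\kappa_S/\kappa_R$ is finite, every element of $\psi(\kappa_S)$ is algebraic over $\kappa_S$. But $\kappa_S$ is algebraically closed in $\kappa_S((t))$, so $\psi(\kappa_S)$ consists of constant series. Thus for $f\in S$ the coefficient $p\,\partial f$ of $t$ in $\Psi(f)$ lies in $\mm_S$.
\end{proof}

\begin{lem}\label{l.tame}
Let $R$ be a discrete valuation ring of characteristic $0$ and residue characteristic $p$, with uniformizer $\pi$ and fraction field $K$. Let $K'/K$ be finite of degree prime to $p$. Then there is a discrete valuation ring $R'$ of $K'$ over $R$ with the following property. If $\delta$ is a derivation of $K$ with $\delta(R)\subset R$ and $\delta\pi=0$, then its unique extension to $K'$ preserves $R'$.
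\end{lem}

\begin{proof}
The local degrees of $K'/K$ add up to $[K':K]$. So we can choose $R'$ such that the extension of completions $\widehat K'/\widehat K$ has degree prime to $p$. This extension is tame. Hence $\widehat R'=R_1[\Pi]$, where $R_1$ is finite \'etale over $\widehat R$ and $\Pi^e=u\pi$, with $u\in R_1^\times$ and $e$ prime to $p$.

The derivation $\delta$ extends to $\widehat R$ by continuity, and then uniquely to $\widehat K'$. It preserves $R_1$ because $R_1$ is \'etale over $\widehat R$. Finally, $\delta\Pi=\Pi\,\delta(u)/(eu)$ lies in $\widehat R'$. So $\delta$ preserves $\widehat R'$, and hence $R'=\widehat R'\cap K'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.charzero}]
Put $g=\dim A$, $G=A[p]$, $L=k(A)$ and $K=[p]^*L$. Suppose that $\ed(L/K;p)<g$, and choose $K'$, $L'$, $L_0$ and $K_0$ as in \eqref{e.subfield}, with $\trdeg_kK_0<g$. Then there is a non-zero $K_0$-derivation $\partial$ of $K'$. Its extension to $L'$ kills $L_0$. So $L'$ has a $K'$-basis consisting of elements killed by $\partial$. We will show that this is impossible.

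Consider the variety $A$, its $p$-torsion points, the minimal polynomial of a primitive element of $K'/K$, the basis just chosen, and the values of $\partial$ on a finite set of generators of $K'$. These data involve finitely many scalars, so they are defined over a subfield $F\subset k$ that is finitely generated over $\QQ$. The field $F$ has a discrete valuation of residue characteristic $p$: take a Gauss valuation on a purely transcendental subfield over which $F$ is finite, and extend it. By the semistable reduction theorem \cite[7.4, Theorem 1]{BLR}, after a finite extension of $F$ we may assume that $A$ has semiabelian reduction at this valuation. We now work over $F$ and keep the notation $A$, $K$, $L$, $K'$, $L'$ and $\partial$.

Let $O\subset F$ be the valuation ring and $\pi$ a uniformizer. Let $\cA$ be the identity component of the N\'eron model of $A$ over $O$, and let $\eta$ be the generic point of its special fibre. Then $\cO_{\cA,\eta}$ is a discrete valuation ring of $L$ with uniformizer $\pi$. So $R=[p]^*\cO_{\cA,\eta}$ is a discrete valuation ring of $K$ with uniformizer $\pi$. Multiplication by $p$ is surjective on the semiabelian special fibre, so $[p](\eta)=\eta$. Thus $\cO_{\cA,\eta}$ lies over $R$.

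Let $D_1,\dots,D_g$ be an $O$-basis of the invariant vector fields on $\cA$. Since $[p]^*\omega=p\,\omega$ for every invariant $1$-form $\omega$, we have
\[ D_i([p]^*f)=p\,[p]^*(D_if)\qquad\text{for all } f\in L . \]
So the derivations $\delta_i=p^{-1}D_i$ preserve $K$ and $R$, and they kill $\pi$. We extend them to $K'$ and $L'$. They form a $K'$-basis of the $F$-derivations of $K'$.

By Lemma~\ref{l.tame} there is a discrete valuation ring $R'$ of $K'$ over $R$ that is preserved by all the $\delta_i$. Multiplying $\partial$ by an element of $K'^\times$ does not change its kernel. So we may assume that
\[ \partial=a_1\delta_1+\dots+a_g\delta_g, \]
where all $a_i$ lie in $R'$ and at least one of them is a unit. Then $\partial(R')\subset R'$.

Let $S$ be a discrete valuation ring of $L'$ over $R'$. The group $G$ acts transitively on the valuation rings of $L$ over $R$. Replacing $S$ by a conjugate, we may assume that $S$ lies over $\cO_{\cA,\eta}$. Lemma~\ref{l.taylor}, applied to $R'\subset S$, gives
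\begin{equation}\label{e.small}
a_1D_1f+\dots+a_gD_gf=p\,\partial f\in\mm_S\qquad\text{for all } f\in\cO_{\cA,\eta}.
\end{equation}
Since $\cA$ is smooth over $O$, there are $f_1,\dots,f_g\in\cO_{\cA,\eta}$ whose differentials form a basis of $\Omega^1_{\cA/O}$ at $\eta$. The matrix $(D_if_j)$ is invertible over $\cO_{\cA,\eta}$. So \eqref{e.small} forces every $a_i$ into $\mm_S$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.main}

It remains to account for the toric part of a semiabelian variety. We use a valuation-theoretic variant of the fixed point method; compare \cite{RY} and \cite{Mey}. A bar over a valued field denotes its residue field.

\begin{lem}\label{l.valuation}
Let $G$ be an elementary abelian $p$-group and let $L/K$ be a $G$-Galois extension of finitely generated fields over $k$. Let $w$ be a $G$-invariant valuation of $L$, trivial on $k$, with finitely generated residue field $\bar L$. Let $I$ be the kernel of the action of $G$ on $\bar L$. Then
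\[ \ed(L/K;p)\ge\rank I+\ed(\bar L/\bar L^G;p) . \]
\end{lem}

\begin{proof}
Put $d=\ed(L/K;p)$, and choose $K'$ and $L_0\subset L'$ attaining the minimum in \eqref{e.subfield}. Each extension of $w$ to $L'$ has a local degree, the degree of the corresponding extension of henselizations. The local degrees add up to $[L':L]$, and each is a multiple of the residue degree; see \cite[\S\S17, 20]{En}. The $p$-group $G$ permutes the extensions of $w$ and preserves their local degrees. Hence there is a $G$-invariant extension $w'$ with $[\bar L':\bar L]$ prime to $p$. The $p$-group $I$ acts on $\bar L'$ over $\bar L$, so it acts trivially. Thus $\bar L'$ is obtained from the $G/I$-extension $\bar L/\bar L^G$ by a base extension of degree prime to $p$.

Restrict $w'$ to $L_0$. Let $\Gamma_0$ be the value group, and let $I_0\supset I$ be the kernel of the action of $G$ on $\bar L_0$. Sending $(g,w'(f))$ to the residue of $g(f)/f$ defines a pairing $I_0\times\Gamma_0\to\mu_p$. Every non-trivial $g\in I_0$ has an eigenvector in $L_0$ with eigenvalue different from $1$. So $I_0$ embeds in $\Hom(\Gamma_0,\mu_p)$. Since $\Gamma_0$ is torsion free, this gives $\rank I_0\le\dim_\QQ(\Gamma_0\otimes\QQ)$. By Abhyankar's inequality,
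\[ \trdeg_k\bar L_0\le d-\dim_\QQ(\Gamma_0\otimes\QQ)\le d-\rank I_0 . \]

Choose $\rank I_0-\rank I$ characters of $G/I$ whose restrictions generate the character group of $I_0/I$. For each of them, adjoin to $\bar L_0$ an eigenvector in $\bar L'$ with that character. We obtain a $G$-stable subfield of $\bar L'$ on which $G/I$ acts faithfully. Its transcendence degree is at most $d-\rank I$. The lemma now follows from \eqref{e.subfield}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By \eqref{e.trivial} only the lower bound needs proof, and by Lemma~\ref{l.monotone}(b) we may take $k=\bar k$. The torsor $[p]_A$ is induced from $[m]_A$ by the homomorphism $A[m]\to A[p]$, $a\mapsto(m/p)a$. So by Lemma~\ref{l.monotone}(a) we may assume that $m=p$.

Write $A$ as an extension of an abelian variety $B$ by a torus $T\simeq\mathbb{G}_m^{\,n}$. We have
\begin{equation}\label{e.abelian}
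\ed([p]_B;p)=\dim B .
\end{equation}
For odd $p$ this is Theorem~\ref{t.isogeny}(a) with $r=2\dim B$. In characteristic zero it is Proposition~\ref{p.charzero}.

By Hilbert's Theorem 90, $k(A)=k(B)(z_1,\dots,z_n)$, where $z_i$ is an eigenfunction for the $i$th coordinate character of $T$. Let $w$ be the monomial valuation of $k(A)$ with values in the lexicographically ordered group $\ZZ^n$ that is trivial on $k(B)$ and has $w(z_i)=e_i$. Its residue field is $k(B)$.

A translation of $A$ commutes with $T$. It therefore preserves $k(B)$ and multiplies each $z_i$ by an element of $k(B)^\times$. So $w$ is invariant under $G=A[p]$, and $G$ acts on the residue field by translations through the surjection $A[p]\to B[p]$. The kernel of this action is $T[p]$, which has rank $n$. Lemma~\ref{l.valuation} and \eqref{e.abelian} give
\[ \ed([p]_A;p)\ge n+\ed([p]_B;p)=n+\dim B=\dim A . \qedhere \]
\end{proof}

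\end{document}
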